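\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lcal}{\mathcal{L}^d}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\title{Optimal transportation for convex costs with arbitrary convex constraints and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every transport plan in $\R^d$ with absolutely continuous first marginal can be replaced by one transport map which is at least as cheap for all Borel convex costs $h(y-x)\in[0,+\infty]$ simultaneously. Hence Monge's problem has a solution for every lower semicontinuous convex cost, and a unique one if the cost is strictly convex on its domain, provided some plan has finite cost. This covers the quadratic cost with any closed convex constraint, without the assumption on flat parts made by Jimenez and Santambrogio. For lower semicontinuous convex costs we also prove that $c$-cyclical monotonicity characterizes optimality when both marginals are absolutely continuous, and that it may fail to do so when only the first one is.
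\end{abstract}

\textbf{Keywords:} optimal transportation, existence of optimal maps, convex constraints, convex order, $c$-cyclical monotonicity

\section{Introduction}

Let $f_0\ll dx$ and $f_1$ be probability measures on $\R^d$. Monge's problem asks for the cheapest map carrying the first onto the second:
$$(M)\quad \inf\left\{\int c(x,T(x))\,df_0(x):\ T_\sharp f_0=f_1\right\}.$$
We study it for $c(x,y)=h(y-x)$, where $h:\R^d\to[0,+\infty]$ is convex. The value $+\infty$ encodes a constraint on the displacement, and the model case is
\begin{equation}\label{cost}
c(x,y)=\begin{cases}|y-x|^2&\text{if } y-x\in C,\\ +\infty&\text{otherwise,}\end{cases}
\end{equation}
with $C$ closed and convex. Such constraints arise in $L^\infty$ transport \cite{CDJ}, and in the strategy of G.~Carlier, L.~De Pascale and F.~Santambrogio \cite{CDS} for costs which are not strictly convex.

The theorems of Y.~Brenier \cite{Bre} and of W.~Gangbo and R.~J.~McCann \cite{GM} rely on dual potentials, which are not available for \eqref{cost} in general. C.~Jimenez and F.~Santambrogio \cite{JS} used instead the density point method of \cite{CDJ}. They proved that the optimal plan for \eqref{cost} is unique and induced by a map when $C$ has at most countably many flat parts. Countability lets them treat the faces of $C$ one at a time, and it is a real restriction as soon as $d\ge3$.

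\begin{ex}
The boundary of the double cone $C=\{\sqrt{z_1^2+z_2^2}+|z_3|\le1\}$ is made of a continuum of segments. A plan may give zero mass to the displacements in each segment, so it need not split into countably many problems of lower dimension.
\end{ex}

For real-valued costs more is known. T.~Champion and L.~De Pascale \cite{CD} solved $(M)$ for all norms, and G.~Liu, M.~Magnabosco and Y.~Xia \cite{LMX} treated powers of a class of norms which excludes the double cone. The closest result to ours is due to M.~Bardelloni and S.~Bianchini \cite{BB}. Building on \cite{BD}, they obtain a Sudakov decomposition, and hence an optimal map, for every real-valued superlinear convex $h$. A remark in their introduction outlines how their method should extend to infinite values and arbitrary growth. Theorem \ref{THM} below is therefore anticipated there in the lower semicontinuous case. We give a complete and short proof, which uses neither potentials nor a decomposition.

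We deduce the existence of optimal maps from a stronger statement, Theorem \ref{DOM}, in which no cost appears: \emph{every plan is dominated by a map, in the convex order of displacements}. To our knowledge this is new, as is Theorem \ref{CYC} on cyclical monotonicity. The proof adapts an argument of F.~Cavalletti and M.~Huesmann \cite{CH}; see also \cite{CD,Gig}. One discretizes the target to bound the density of the interpolated measures, and a volume count then shows that two branches leaving the same set must cross. Our addition is to run this argument on plans which are minimal for the convex order. This order passes to weak limits, and an exchange at a crossing improves all convex costs at once.

Section 2 contains the statements, and Section 3 shows in which sense their assumptions are sharp. The proofs are in Sections 4 and 5. The last section gives applications to $L^\infty$ problems and to the existence of admissible maps.

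\section{Main results}

Let $\Pi(f_0,f_1)$ be the set of probability measures on $\R^d\times\R^d$ with marginals $f_0$ and $f_1$. It is compact and metrizable for weak convergence. The Kantorovich problem is
$$(MK)\quad\inf\left\{\int h(y-x)\,d\gamma(x,y):\ \gamma\in\Pi(f_0,f_1)\right\}.$$
If $h$ is lower semicontinuous (l.s.c.) and some plan has finite cost, then $(MK)$ has a solution, and every solution is concentrated on a $c$-cyclically monotone set \cite{AP}.

\begin{defi}
\begin{enumerate}
\item A convex function $h$ is {\bf strictly convex} if it is so on its domain $\{h<+\infty\}$.
\item A plan is {\bf induced by a map} if it equals $\gamma_T:=(\Id\times T)_\sharp f_0$ for a Borel map $T$.
\item The {\bf displacement law} of a plan is its image under $(x,y)\mapsto y-x$.
\item A set $\Gamma\subset\{c<+\infty\}$ is {\bf $c$-cyclically monotone} if $\sum_{i<n}c(x_i,y_i)\le\sum_{i<n}c(x_{i+1},y_i)$ whenever $(x_0,y_0),\dots,(x_{n-1},y_{n-1})\in\Gamma$ and $x_n=x_0$.
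\end{enumerate}
\end{defi}

Our first theorem requires no moment assumption.

\begin{thm}\label{DOM}
Let $f_0\ll dx$, $\gamma\in\Pi(f_0,f_1)$ and $\e>0$. Every neighbourhood of $\gamma$ in $\Pi(f_0,f_1)$ contains a plan $\gamma_T$ with the following property. There are random vectors $V$ and $W$, distributed according to the displacement laws of $\gamma$ and of $\gamma_T$ respectively, such that
\begin{equation}\label{mart}
\E|V-W|^2\le\e^2,\qquad \E[V-W\mid W]=0.
\end{equation}
In particular, for every Borel convex function $h:\R^d\to[0,+\infty]$,
\begin{equation}\label{all}
\int h(T(x)-x)\,df_0(x)\le\int h(y-x)\,d\gamma(x,y).
\end{equation}
\end{thm}

\begin{thm}\label{THM}
Let $f_0\ll dx$, let $h:\R^d\to[0,+\infty]$ be Borel and convex, and assume that some plan has finite cost.
\begin{enumerate}
\item[i)] We have $\inf(M)=\inf(MK)$, and every solution of $(MK)$ is a weak limit of solutions induced by maps. In particular $(M)$ has a solution if $h$ is l.s.c.
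\item[ii)] If $h$ is strictly convex, then $(MK)$ has at most one solution, and it is induced by a map.
\end{enumerate}
\end{thm}

\begin{coro}\label{COR}
Let $C\subset\R^d$ be any closed convex set and let $c$ be given by \eqref{cost}. If $f_0\ll dx$ and some plan has finite cost, then $(M)$ and $(MK)$ have unique solutions $T$ and $\gamma_T$.
\end{coro}

\begin{proof}[Proof of the corollary]
The function equal to $|z|^2$ on $C$ and to $+\infty$ elsewhere is l.s.c. and strictly convex.
\end{proof}

Cyclical monotonicity implies optimality for real-valued l.s.c. costs \cite{ST}, but not for costs with infinite values \cite{AP}. For convex costs the situation is as follows. Observe that i) involves no measure, and so no assumption of finite total cost.

\begin{thm}\label{CYC}
Let $h:\R^d\to[0,+\infty]$ be l.s.c. and convex.
\begin{enumerate}
\item[i)] If $h$ is strictly convex and $\Gamma$ is a Borel $c$-cyclically monotone set, then for Lebesgue-a.e. $x$ there is at most one $y$ with $(x,y)\in\Gamma$.
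\item[ii)] If $f_0\ll dx$ and $f_1\ll dx$, a plan of finite cost is optimal if and only if it is concentrated on a $c$-cyclically monotone set.
\item[iii)] Statement ii) is false without the assumption $f_1\ll dx$, already for a cost \eqref{cost} in $\R^5$ and compactly supported measures.
\end{enumerate}
\end{thm}

\section{Comments on the assumptions}

Among superlinear l.s.c. costs, the strictly convex ones are exactly those for which optimal plans are always induced by maps. In particular, a closed set $C$ satisfies the conclusion of Corollary \ref{COR} if and only if it is convex.

\begin{prop}
Let $h:\R^d\to[0,+\infty]$ be l.s.c. with $h(z)/|z|\to+\infty$ as $|z|\to\infty$, and let $f_0$ be uniform on a ball. Assume that, whenever $f_1$ can be reached at finite cost, all solutions of $(MK)$ are induced by maps. Then $h$ is convex and strictly convex.
\end{prop}

\begin{proof}
Let $a\ne b$ be in the domain of $h$, let $\theta\in(0,1)$ and set $z=\theta a+(1-\theta)b$. Minimize $\int h\,d\sigma$ among probability measures with barycenter $z$. Minimizing sequences are uniformly integrable, so minimizers exist. Let $\sigma$ be one of them, take independent $X\sim f_0$ and $Z\sim\sigma$, and let $f_1$ be the law of $X+Z$. The displacement law of any plan has barycenter $z$, so the law of $(X,X+Z)$ is optimal. It is induced by a map only if $\sigma=\delta_z$. Thus $\delta_z$ is the only minimizer, and $h(z)<\theta h(a)+(1-\theta)h(b)$.
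\end{proof}

Flat parts do play a role, but it concerns the regularity required of $f_0$. Part i) below is a variant of the main lemma of \cite{JS}. Part ii) is in the spirit of the examples known for the distance cost \cite{AKP,AP}.

\begin{prop}
Let $d\ge2$, let $C$ be closed and convex, and let $c$ be given by \eqref{cost}.
\begin{enumerate}
\item[i)] If $\partial C$ contains no nontrivial segment, Corollary \ref{COR} holds for every $f_0$ which vanishes on Lipschitz hypersurfaces.
\item[ii)] If $\partial C$ contains a nontrivial segment, let $\omega:(0,1]\to[1,\infty)$ be any nonincreasing function with $\omega(0^+)=+\infty$. There are compactly supported $f_0,f_1$ such that $f_0(B(x,r))\le6^dr^d\omega(r)$ for all $x$ and all $r\le1$, some plan has finite cost, and no map has finite cost.
\end{enumerate}
\end{prop}

\begin{proof}
i) Let $\Gamma$ be a $c$-cyclically monotone set carrying an optimal plan. For $a\ne b$ in $C$, choose $r>0$ with $8r<|b-a|$ and $B(\frac{a+b}2,2r)\subset C$. Let $A$ be the set of $x$ which have in $\Gamma$ one displacement in $B(a,r)$ and one in $B(b,r)$. Countably many such sets cover the points with two images.

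Suppose that $x,x'\in A$ and $x'-x=sw$, with $0<s\le\frac12$ and $w\in B(b-a,r)$. Take a displacement $v\in B(b,r)$ at $x$ and a displacement $v'\in B(a,r)$ at $x'$. Since $v-w/2$ and $v'+w/2$ lie in $C$, so do $v-sw$ and $v'+sw$. Exchanging the two targets changes the cost by
$$2s\langle w,v'-v+sw\rangle\le2s\big(3r|w|-|w|^2/2\big)<0,$$
which is impossible. Hence $A$ is locally contained in a Lipschitz graph over $(b-a)^\perp$, and every optimal plan is induced by a map. Uniqueness follows by averaging two solutions.

ii) Let $[a,b]\subset\partial C$ with $a\neq b$, and choose coordinates such that $a_d=b_d$ and $C\subset\{z_d\le a_d\}$. Choose integers $1\le n_1<n_2<\cdots$ so sparse that $N(k):=\#\{l:n_l\le k\}$ satisfies $2^{N(k)}\le\omega(2^{-k})$ for all $k\geq 0$. Let $X_d$ be uniform on $[0,1]$. For $i<d$, let the $j$-th binary digit of $X_i$ be the digit of $X_d$ of rank $n_{(d-1)(j-1)+i}$. Let $f_0$ be the law of $X$. A dyadic cube of side $2^{-k}$ prescribes at least $dk-N(k)$ digits of $X_d$, so its mass is at most $2^{-dk}\omega(2^{-k})$. This gives the bound on balls.

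Let $Z$ be uniform on $\{a,b\}$ and independent of $X$, and let $f_1$ be the law of $X+Z$. For a plan of finite cost, $y_d-x_d$ is at most $a_d$ and has mean $a_d$, so it equals $a_d$ a.e. As $X$ is a function of $X_d$, the point $x$ is then a prescribed function of $y$. So the law of $(X,X+Z)$ is the only plan of finite cost, and it is not induced by a map.
\end{proof}

We do not determine, for a general $C$, exactly which singular measures $f_0$ are allowed.

\section{Proof of Theorems \ref{DOM} and \ref{THM}}

\subsection{Preliminary results}

All measures are finite and positive; results on probability measures are applied to them after normalization. To \emph{glue} two measures along a common marginal means to take their conditionally independent product over it. For a measure $\alpha$ on $\R^d\times\R^d$ and $t\in[0,1]$ we set
$$\alpha_t:=((1-t)x+ty)_\sharp\alpha,\qquad Q(\alpha):=\int|y-x|^2\,d\alpha.$$
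Thus $\alpha_0$ and $\alpha_1$ are the marginals of $\alpha$. We first recall Jensen's inequality without semicontinuity.

\begin{lem}\label{jensen}
Let $V-W$ be integrable with $\E[V-W\mid W]=0$, and let $h:\R^d\to[0,+\infty]$ be Borel and convex. Then $\E h(W)\le\E h(V)$. If $h$ is strictly convex and the two sides are finite and equal, then $V=W$ a.s.
\end{lem}

\begin{proof}
By conditioning we may assume that $W=w$ is constant and $\E h(V)<\infty$. In finite dimension, the mean of an integrable random vector with values in a convex set belongs to that set. (Otherwise, by separation, the vector lies a.s. in a hyperplane, and one concludes by induction on the dimension.) Applying this to $(V,h(V))$ and the epigraph of $h$ gives the inequality. If $V$ is not constant, a hyperplane cuts its law into two parts with distinct barycenters. Applying the inequality to each part, and then strict convexity, gives $h(w)<\E h(V)$.
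\end{proof}

\begin{defi}
For compactly supported measures on $\R^d\times\R^d$, we write $\alpha'\preceq\alpha$ if they have the same marginals and $\int\varphi(y-x)\,d\alpha'\le\int\varphi(y-x)\,d\alpha$ for every convex $\varphi:\R^d\to\R$. We call $\alpha$ {\bf minimal} if $\alpha'\preceq\alpha$ implies $Q(\alpha')=Q(\alpha)$.
\end{defi}

The relation $\preceq$ is transitive and additive. It passes to weak limits of measures supported in a fixed compact set. Minimizing $Q$ on the compact set $\{\alpha':\alpha'\preceq\alpha\}$ shows that for every $\alpha$ there is a minimal $\alpha'\preceq\alpha$.

We use Strassen's theorem \cite{Str} in the following form. If $\alpha'\preceq\alpha$ are probability measures, there are random vectors $W$ and $V$, having the displacement laws of $\alpha'$ and $\alpha$, with $\E[V\mid W]=W$. Then
\begin{equation}\label{pyth}
\E|V-W|^2=Q(\alpha)-Q(\alpha').
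\end{equation}
By Lemma \ref{jensen}, $\alpha'$ is then at least as cheap as $\alpha$ for every Borel convex cost.

\begin{lem}\label{swap}
Let $\alpha,\beta$ be compactly supported and $t\in(0,1)$, and assume that $\alpha_t$ and $\beta_t$ are not mutually singular. There is a nonzero measure $\lambda$ on quadruples $(x,y,x',y')$ such that $(x,y)_\sharp\lambda\le\alpha$, $(x',y')_\sharp\lambda\le\beta$ and, with $v=y-x$ and $v'=y'-x'$,
\begin{equation}\label{mix}
y'-x=tv+(1-t)v',\qquad y-x'=(1-t)v+tv'\qquad\lambda\text{-a.e.}
\end{equation}
The measure
$$\eta:=\alpha+\beta-(x,y)_\sharp\lambda-(x',y')_\sharp\lambda+(x,y')_\sharp\lambda+(x',y)_\sharp\lambda$$
satisfies $\eta\preceq\alpha+\beta$. If $\alpha_1\perp\beta_1$, then $Q(\eta)<Q(\alpha+\beta)$.
\end{lem}

\begin{proof}
Disintegrate $\alpha$ and $\beta$ with respect to $z=(1-t)x+ty$, and set
$$\lambda=\int\alpha(\cdot\mid z)\otimes\beta(\cdot\mid z)\,d(\alpha_t\wedge\beta_t)(z).$$
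Then $x+tv=x'+tv'$ holds $\lambda$-a.e. This gives \eqref{mix}, and $\eta\preceq\alpha+\beta$ follows by convexity. Moreover
$$Q(\alpha+\beta)-Q(\eta)=2t(1-t)\int|v-v'|^2\,d\lambda .$$
Finally $y-y'=(1-t)(v-v')$, and $y\ne y'$ holds $\lambda$-a.e. if $\alpha_1\perp\beta_1$.
\end{proof}

\begin{lem}\label{density}
Let $\alpha$ be compactly supported with $\alpha_0\le\kappa\lcal$. There is $\alpha'\preceq\alpha$ such that $\alpha'_t\le\kappa(1-t)^{-d}\lcal$ for all $t\in(0,1)$.
\end{lem}

\begin{proof}
Let $q_n$ be Borel maps taking finitely many values on the support of $\alpha_1$, with $|q_n(y)-y|\le1/n$. Then $\alpha^n:=(x,q_n(y))_\sharp\alpha$ converges to $\alpha$. Choose a minimal $\eta^n\preceq\alpha^n$. It is a finite sum of measures $m_j\otimes\delta_{y_j}$, with distinct points $y_j$ and $m_j\le\kappa\lcal$.

The measure $(m_j\otimes\delta_{y_j})_t$ is the image of $m_j$ under a homothety of ratio $1-t$, so it is bounded by $\kappa(1-t)^{-d}\lcal$. By minimality and Lemma \ref{swap}, these measures are mutually singular. Their sum $\eta^n_t$ therefore obeys the same bound. Any weak cluster point $\alpha'$ of $(\eta^n)$ has the required properties.
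\end{proof}

\subsection{The proof for compactly supported plans}

The next lemma says that two transports starting from a common set can be made to cross, without increasing any convex cost.

\begin{lem}\label{central}
Let $\alpha,\beta$ be compactly supported, with $\alpha_0,\beta_0$ absolutely continuous and not mutually singular. There are $\alpha'\preceq\alpha$, $\beta'\preceq\beta$ and $t\in(0,1)$ such that $\alpha'_t$ and $\beta'_t$ are not mutually singular.
\end{lem}

\begin{proof}
Choose $\kappa>0$ and a compact set $K$ with $|K|>0$ such that $\alpha_0,\beta_0\ge\kappa\lcal|_K$. It is enough to modify submeasures of $\alpha$ and $\beta$, so we may assume $\alpha_0=\beta_0=\kappa\lcal|_K$. Take $\alpha',\beta'$ from Lemma \ref{density}, and let $R$ bound $|y-x|$ on their supports. Both $\alpha'_t$ and $\beta'_t$ have mass $\kappa|K|$ and are concentrated on $K+\overline{B(0,tR)}$. If they are mutually singular, then
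$$2\kappa|K|\le\kappa(1-t)^{-d}\,\big|K+\overline{B(0,tR)}\big|.$$
Since $K$ is compact, the right-hand side tends to $\kappa|K|$ as $t\to0$. The inequality thus fails for small $t$.
\end{proof}

\begin{prop}\label{minimal}
A minimal measure $\gamma$ with $\gamma_0\ll dx$ is concentrated on the graph of a Borel map.
\end{prop}

\begin{proof}
Otherwise there is a ball $B$, with rational center and radius, such that $0<\gamma(B\mid x)<1$ on a set of positive $\gamma_0$-measure. Let $\alpha$ be the restriction of $\gamma$ to $\{y\in B\}$, and let $\beta=\gamma-\alpha$. Take $\alpha',\beta',t$ from Lemma \ref{central}. The measures $\alpha'_1=\alpha_1$ and $\beta'_1=\beta_1$ are mutually singular. Lemma \ref{swap} then gives $\eta\preceq\alpha'+\beta'\preceq\gamma$ with $Q(\eta)<Q(\gamma)$, a contradiction.
\end{proof}

\subsection{The proof in the general case}

\begin{proof}[Proof of Theorem \ref{DOM}]
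For $\gamma',\gamma\in\Pi(f_0,f_1)$, write $\gamma'\preceq_\e\gamma$ if their displacement laws have a coupling $(W,V)$ satisfying \eqref{mart}. This relation has two properties.
\begin{itemize}
\item[(a)] If $\gamma''\preceq_\e\gamma'$ and $\gamma'\preceq_{\e'}\gamma$, then $\gamma''\preceq_{\e+\e'}\gamma$. Indeed, glue the couplings $(U,W)$ and $(W,V)$ along $W$. Then $\E[V-W\mid U,W]=0$, so $\E[V-U\mid U]=0$, and the $L^2$ bound is the triangle inequality.
\item[(b)] The set $\{\gamma':\gamma'\preceq_\e\gamma\}$ is closed. Indeed, the couplings are tight, and the $L^2$ bound passes to the limit. It also makes $V-W$ uniformly integrable, so the identities $\E[(V-W)\varphi(W)]=0$, for bounded continuous $\varphi$, pass to the limit too.
\end{itemize}
For $k\ge1$, let $\mathcal U_k$ be the open set of plans $\gamma$ such that
$$\int\min(1,|y-g(x)|)\,d\gamma<1/k\quad\text{for some continuous } g:\R^d\to\R^d.$$
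A plan in $\bigcap_k\mathcal U_k$ is induced by a map, because $y$ is then an a.e. limit of continuous functions of $x$.

\emph{Step 1: for all $\gamma$, $k$ and $\e$, every neighbourhood of $\gamma$ contains some $\gamma'\in\mathcal U_k$ with $\gamma'\preceq_\e\gamma$.}
Write $\gamma=\alpha+\rho$, where $\alpha$ has compact support and $\rho$ has mass less than $1/(2k)$. Partition $\R^d$ into cubes $P$ of side $1/n$. For each $P$ choose a minimal $\eta^P\preceq\alpha|_{P\times\R^d}$, and set $\eta^n=\sum_P\eta^P$. Then $\eta^n\preceq\alpha$, and $\eta^n$ is concentrated on a graph by Proposition \ref{minimal}. By Lusin's theorem, $\eta^n+\rho\in\mathcal U_k$.

On each $P\times\R^d$, the measures $\eta^n$ and $\alpha$ have the same second marginal. Hence $\eta^n\to\alpha$ weakly, and $Q(\eta^n)\to Q(\alpha)$. Couple the displacement laws of $\eta^n$ and $\alpha$ by Strassen's theorem, and couple that of $\rho$ with itself diagonally. By \eqref{pyth}, $\gamma'=\eta^n+\rho$ has the required properties for large $n$.

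\emph{Step 2: iteration.}
Let $\gamma^0=\gamma$, and let $B_0$ be a closed ball centered at $\gamma$ inside the given neighbourhood. By Step 1, we can choose inductively plans $\gamma^k\preceq_{\e2^{-k}}\gamma^{k-1}$ and closed balls $B_k\subset B_{k-1}\cap\mathcal U_k$, centered at $\gamma^k$, with positive radii tending to $0$. The sequence $(\gamma^k)$ converges to a plan in $B_0\cap\bigcap_k\mathcal U_k$, which is therefore of the form $\gamma_T$. By (a) and (b), $\gamma_T\preceq_\e\gamma$. Inequality \eqref{all} follows from Lemma \ref{jensen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM}]
Part i) is immediate from Theorem \ref{DOM}. For ii), let $\gamma$ be optimal and let $\alpha\neq0$ be its restriction to $B(0,R)\times B(0,R)$. If $\alpha'\preceq\alpha$, then $\gamma-\alpha+\alpha'$ costs no more than $\gamma$, so $\alpha'$ and $\alpha$ have the same finite cost. Strassen's theorem, the equality case of Lemma \ref{jensen} and \eqref{pyth} give $Q(\alpha')=Q(\alpha)$. Thus $\alpha$ is minimal, and it is concentrated on a graph. As $R$ is arbitrary, $\gamma$ is induced by a map. The average of two solutions is again a solution, hence is induced by a map, and this forces the two to coincide.
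\end{proof}

\section{Proof of Theorem \ref{CYC}}

\subsection{Preliminary results}

Here $h$ is l.s.c. and convex, so its domain $C$ is convex and $\sigma$-compact. For $v\in C$, let
$$E(v):=\{v+u:\ v+\e u\in C\text{ and }v-\e u\in C\text{ for some }\e>0\}$$
be the affine hull of the face of $C$ generated by $v$. We use three elementary facts.
\begin{itemize}
\item[(E1)] The set $C$ contains a neighbourhood of $v$ in $E(v)$. Hence $h|_{E(v)}$ is finite and continuous near $v$. If $u$ is interior to $C\cap E(v)$ in $E(v)$, then $E(u)\supset E(v)$.
\item[(E2)] If $v$ is a convex combination of points $v_i\in C$ with positive weights, then $E(v_i)\subset E(v)$ for all $i$.
\item[(E3)] The map $v\mapsto E(v)$ is Borel with values in the space of affine subspaces, since $\{(v,w):w\in E(v)\}$ is $\sigma$-compact.
\end{itemize}
The relation $E\not\subset E'$ between affine subspaces is open. It is therefore a countable union of products $\ocal\times\ocal'$ of open sets.

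\begin{lem}\label{mixing}
Let $\alpha,\beta$ have finite cost, with $\alpha_0,\beta_0$ absolutely continuous and not mutually singular. Assume that their displacement laws are concentrated on Borel sets $A,B\subset C$ respectively. There are a measure $\eta$ of finite cost with the marginals of $\alpha+\beta$, and a nonzero $\zeta\le\eta$ with $\zeta_0\le\alpha_0$ and $\zeta_1\le\beta_1$, such that for $\zeta$-a.e. $(x,y)$
$$E(y-x)\supset E(a)\cup E(b)\quad\text{for some }a\in A,\ b\in B.$$
\end{lem}

\begin{proof}
By inner regularity we may assume that $A$, $B$ and the supports of $\alpha,\beta$ are compact; the discarded parts are added back to $\eta$. Take $\alpha',\beta',t$ from Lemma \ref{central}. Apply Lemma \ref{swap} to them to get $\lambda$ and $\eta$, and set $\zeta=(x,y')_\sharp\lambda$. Testing $\alpha'\preceq\alpha$ with the distance to $\conv A$ shows that $v\in\conv A$ holds $\lambda$-a.e. Similarly $v'\in\conv B$. We conclude by \eqref{mix} and (E2).
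\end{proof}

In the next two lemmas we fix marginals $f_0\ll dx$ and $f_1$. A plan is called \emph{admissible} if it has finite cost, and we assume that such a plan exists. We first find the largest face available at each point. A similar maximization of dimension is used for martingale transport in \cite{DT}.

\begin{lem}\label{faces}
There are a Borel family of affine spaces $E_x$ and an admissible plan $\bar\gamma$ such that:
\begin{enumerate}
\item[i)] for every admissible plan, $E(y-x)\subset E_x$ a.e.;
\item[ii)] the restriction $\hat\gamma$ of $\bar\gamma$ to $\{E(y-x)=E_x\}$ has a first marginal equivalent to $f_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For an admissible $\gamma$, let $k_\gamma(x)$ be the essential supremum of $\dim E(y-x)$ under $\gamma(\cdot\mid x)$. Any sequence of admissible plans has an admissible convex combination with positive weights. The function $k_\gamma$ of this combination is a.e. the supremum of those of the sequence. Hence some admissible $\bar\gamma$ maximizes $\int k_\gamma\,df_0$, and $k:=k_{\bar\gamma}$ satisfies $k\ge k_\gamma$ a.e. for every admissible $\gamma$. Let $\hat\gamma$ be the restriction of $\bar\gamma$ to $\{\dim E(y-x)=k(x)\}$. Its first marginal is equivalent to $f_0$.

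Let $\gamma$ be admissible. We claim that, for $f_0$-a.e. $x$,
\begin{equation}\label{incl}
E(y'-x)\subset E(y-x)\quad\text{for }\hat\gamma(\cdot\mid x)\otimes\gamma(\cdot\mid x)\text{-a.e. }(y,y').
\end{equation}
Otherwise there are an integer $j$ and open sets $\ocal,\ocal'$, with $E'\not\subset E$ for all $E\in\ocal$ and $E'\in\ocal'$, such that
$$\alpha=\hat\gamma|_{\{k(x)=j,\ E(y-x)\in\ocal\}}\quad\text{and}\quad\beta=\gamma|_{\{E(y-x)\in\ocal'\}}$$
have first marginals which are not mutually singular. Apply Lemma \ref{mixing} with $A=\{v:E(v)\in\ocal,\ \dim E(v)=j\}$ and $B=\{v:E(v)\in\ocal'\}$. The admissible plan $\frac12(\bar\gamma+\gamma-\alpha-\beta+\eta)$ gives positive mass to pairs with $k(x)=j$ and $\dim E(y-x)>j$. This contradicts the maximality of $k$.

With $\gamma=\bar\gamma$, \eqref{incl} shows that $E(y-x)$ is $\hat\gamma(\cdot\mid x)$-a.e. constant. We call this constant $E_x$. Then ii) holds, and i) is \eqref{incl}.
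\end{proof}

The ergodic theorem was used by M.~Beiglb\"ock \cite{Bei} to prove the optimality of monotone plans for finite costs. Here the difficulty is to close a long chain at finite cost.

\begin{lem}\label{closing}
Let $\gamma$ be admissible and concentrated on a $c$-cyclically monotone set. Assume that, whenever $\gamma(dx,dy)$ is glued along $y$ with an admissible plan $\eta(dx',dy)$, one has $E_x=E_{x'}$ a.e. Then $\gamma$ is optimal.
\end{lem}

\begin{proof}
Suppose that $\gamma^*$ is strictly cheaper than $\gamma$. Then so is $\eta=(1-\theta)\gamma^*+\theta\bar\gamma$ for small $\theta>0$. Consider the stationary Markov chain $\dots,y_{-1},x_0,y_0,x_1,\dots$ in which $(x_i,y_i)$ has law $\gamma$ and $(x_{i+1},y_i)$ has law $\eta$. Almost surely, all the spaces $E_{x_i}$ equal one space $E$, which contains $y_i-x_i$ and $y_i-x_{i+1}$ for all $i$. Each $x_{i+1}-x_i$ is then parallel to $E$, so $y_i-x_j\in E$ for all $i,j$. Set
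$$S_n=\sum_{i=0}^{n-1}\big(c(x_i,y_i)-c(x_{i+1},y_i)\big).$$
The terms are integrable and have positive mean. By Birkhoff's theorem, $S_n\to+\infty$ with positive probability. Given $x_0$, this event is independent of $y_{-1}$. Moreover, the event $\{E(y_{-1}-x_0)=E\}$ has a.s. positive conditional probability given $x_0$, because $\eta\ge\theta\hat\gamma$. So with positive probability both events occur.

By Poincar\'e's recurrence theorem, a.s. $y_{n-1}\to y_{-1}$ along some subsequence. On the two events above, $y_{n-1}-x_0$ then tends to $y_{-1}-x_0$ within $E=E(y_{-1}-x_0)$. By (E1), $c(x_0,y_{n-1})$ is eventually bounded along the subsequence. But cyclical monotonicity gives
$$S_n\le c(x_0,y_{n-1})-c(x_n,y_{n-1})\le c(x_0,y_{n-1}),$$
a contradiction.
\end{proof}

\subsection{The proof of i) and ii)}

\begin{proof}[Proof of ii)]
Only sufficiency has to be proved. Since $f_1\ll dx$, Lemma \ref{faces} also applies with the roles of $x$ and $y$ exchanged. It gives spaces $E'_y$ with $E(y-x)\subset E'_y$ a.e. for every admissible plan.

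We claim that $E_x\subset E'_y$ a.e. for every admissible $\gamma$. Otherwise there are open sets $\ocal,\ocal'$, with $E\not\subset E'$ for all $E\in\ocal$ and $E'\in\ocal'$, such that $\beta=\gamma|_{\{E_x\in\ocal,\ E'_y\in\ocal'\}}$ is nonzero. Let $\alpha=\hat\gamma|_{\{E_x\in\ocal\}}$, so that $\beta_0\ll\alpha_0$. Apply Lemma \ref{mixing} with $A=\{v:E(v)\in\ocal\}$ and $B=C$. The admissible plan $\frac12(\bar\gamma+\gamma-\alpha-\beta+\eta)$ gives positive mass to pairs for which $E'_y\in\ocal'$ and $E(y-x)$ contains an element of $\ocal$. This contradicts $E(y-x)\subset E'_y$.

By symmetry, $E_x=E'_y$ a.e. for every admissible plan. The assumption of Lemma \ref{closing} follows.
\end{proof}

When the target is singular, we obtain that assumption by stopping the transport after a short time.

\begin{proof}[Proof of i)]
Suppose that the statement fails. By the Jankov--von Neumann selection theorem and Lusin's theorem, there are a compact set $K_*$ of positive measure and continuous maps $v_1,v_2:K_*\to\R^d$ such that $v_1(x)\ne v_2(x)$, $(x,x+v_i(x))\in\Gamma$, and $h(v_i)$ is bounded. Redefine $h$ as $+\infty$ outside $\conv(v_1(K_*)\cup v_2(K_*))$. Now $C$ is compact, $h$ is bounded on $C$, and the union of the two graphs is still $c$-cyclically monotone.

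\emph{Step 1: short-time problems.}
For a compact $K\subset K_*$ with $|K|>0$ and for $s\in(0,1]$, let
$$\gamma^{K,s}=\sum_{i=1,2}\big(\Id\times(\Id+sv_i)\big)_\sharp\lcal|_K .$$
Let $P(K,s)$ be the transport problem between its marginals for the cost $c_s(x,z)=h((z-x)/s)$. We call $(z-x)/s$ the \emph{velocity}. A plan is admissible exactly when its velocities lie in $C$.

The measure $\gamma^{K,s}$ is concentrated on a $c_s$-cyclically monotone set. Indeed, if $z=x+sv$ and $y=x+v$, convexity gives $c(x',y)\le s\,c_s(x',z)+(1-s)h(v)$ for every $x'$. It suffices to sum this along a cycle and to use the $c$-cyclical monotonicity of the two graphs.

Let $E_x^{K,s}$ be the spaces of velocities given by Lemma \ref{faces} for $P(K,s)$. Then
\begin{equation}\label{mono}
E_x^{K',s'}\subset E_x^{K,s}\quad\text{for a.e. }x\in K',\qquad\text{if }K'\subset K,\ s'\le s.
\end{equation}
To see this, take an admissible plan for $P(K',s')$. Glue it with the part between times $s'$ and $s$ of the trajectories $x+\tau v_i(x)$, $x\in K'$, and add $\gamma^{K,s}-\gamma^{K',s}$. The result is admissible for $P(K,s)$. Each velocity $w$ has been replaced by $\frac{s'}sw+(1-\frac{s'}s)v$ with $v\in C$, so \eqref{mono} follows from (E2).

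\emph{Step 2: choice of $K$ and $s$.}
Let $k$ be the least integer such that $\{x\in K_0:\dim E_x^{K_0,s_0}=k\}$ has positive measure for some pair $(K_0,s_0)$. Fix such a pair, write $E_x=E_x^{K_0,s_0}$, and let $\bar\gamma,\hat\gamma$ be given by Lemma \ref{faces} for $P(K_0,s_0)$. By (E1), we can find $r,\kappa>0$, a compact set $K\subset\{\dim E_x=k\}$ of positive measure, and $\beta\le\hat\gamma$ with $\beta_0=2\kappa\lcal|_K$, whose velocities $w$ satisfy
$$w\in E_x,\qquad \overline{B(w,r)}\cap E_x\subset C.$$
Choose $s\in(0,s_0)$ with $s\diam(C)<r(s_0-s)$. By \eqref{mono} and the minimality of $k$, we have $E_x^{K,s}=E_x$ a.e. on $K$.

\emph{Step 3: $\gamma^{K,s}$ is optimal.}
Let $\eta$ be admissible for $P(K,s)$. Glue $\gamma^{K,s}(dx,dz)$ with $\eta(dx',dz)$ along $z$, and then with $\kappa^{-1}\beta(dx,dy)$ along $x$. Almost everywhere,
$$z=x+sv=x'+sw',\qquad y=x+s_0w,$$
with $v\in C\cap E_x$, $w'\in C$, and $w$ as in Step 2. The vector
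$$u:=\frac{y-z}{s_0-s}=w+\frac s{s_0-s}(w-v)$$
lies in $B(w,r)\cap E_x$. Hence $u\in C$ and $E(u)\supset E_x$, by (E1). Therefore
$$\tilde w:=\frac{y-x'}{s_0}=\frac s{s_0}w'+\Big(1-\frac s{s_0}\Big)u$$
belongs to $C$, and $E(\tilde w)\supset E_x$ by (E2).

The image of the glued measure under $(x',y)$, multiplied by $\kappa$, has the same marginals as $\beta$. Substituting it for $\beta$ in $\bar\gamma$ gives an admissible plan for $P(K_0,s_0)$, so $E(\tilde w)\subset E_{x'}$ a.e. Thus $E_x\subset E_{x'}$, and equality holds because both spaces have dimension $k$.

By Lemma \ref{closing}, $\gamma^{K,s}$ is optimal for the strictly convex cost $c_s$. It is not induced by a map, which contradicts Theorem \ref{THM} ii).
\end{proof}

\subsection{The counterexample}

To prove iii), we embed the irrational rotation of the example in \cite{AP} into a convex constraint. Identify $\R^5$ with the real trigonometric polynomials of degree at most $2$, with the $L^2$ norm. Let $C$ be the closed convex cone of nonnegative polynomials, and let $c$ be given by \eqref{cost}.

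Let $X$ be the set of polynomials whose $C^2$ distance to some translate of $4\cos\tau$ is less than $\e$. This set is open, bounded and invariant under translations of $\tau$. We have $4\cos\tau=4-2|e^{i\tau}-1|^2$. Hence, for small $\e$, every $x\in X$ has a unique maximum point $\theta(x)\in\R/2\pi\mathbb Z$, with value $r(x)$, and
\begin{equation}\label{peak}
x(\tau)\le r(x)-|e^{i\tau}-e^{i\theta(x)}|^2\quad\text{for all }\tau.
\end{equation}
Fix $a$ with $a/\pi$ irrational, and set
$$y_{\theta,r}(\tau)=r-(\cos(\tau-\theta)-\cos a)^2,\qquad T_\pm(x)=y_{\theta(x)\pm a,\,r(x)}.$$
The first Fourier mode of $y_{\theta,r}$ determines $\theta$, so $T_+\ne T_-$ everywhere. Since
$$|\cos(\tau-\theta\mp a)-\cos a|\le|e^{i\tau}-e^{i\theta}|,$$
inequality \eqref{peak} gives $T_\pm(x)-x\in C$.

Let $f_0$ be uniform on $X$. Translations of $\tau$ preserve $f_0$ and $r$, and they shift $\theta$. So $\theta$ is uniform and independent of $r$ under $f_0$. Consequently $T_+$ and $T_-$ send $f_0$ to the same compactly supported measure $f_1$, at finite cost.

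Consider a cycle $x_0,\dots,x_n=x_0$ in $X$ with $T_+(x_i)-x_{i+1}\in C$ for all $i$. Evaluating this polynomial at $\theta(x_{i+1})$ gives
$$r(x_i)-r(x_{i+1})\ge\big(\cos(\theta(x_{i+1})-\theta(x_i)-a)-\cos a\big)^2.$$
Summing over the cycle, we find that $r(x_i)$ is constant and that $\theta(x_{i+1})-\theta(x_i)\in\{0,2a\}$. As $a/\pi$ is irrational, all these increments vanish. All the targets $T_+(x_i)$ then coincide, and permuting them does not change the cost. Any other cycle has infinite cost after permutation. So the graph of $T_+$ is $c$-cyclically monotone, and the same argument applies to $T_-$. By Corollary \ref{COR}, at most one of the two plans is optimal. \qed

\medskip
We do not know the smallest dimension in which such an example exists.

\section{An application to $L^\infty$ problems and admissible maps}

Applied to the function equal to $0$ on $C$ and to $+\infty$ elsewhere, \eqref{all} turns any plan satisfying a Borel convex constraint into a map satisfying it. This gives a marriage theorem for maps.

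\begin{thm}
Let $C$ be closed and convex, and let $f_0\ll dx$. There is a Borel map $T$ with $T_\sharp f_0=f_1$ and $T(x)-x\in C$ for $f_0$-a.e. $x$ if and only if $f_0(A)\le f_1(A+C)$ for every compact set $A$.
\end{thm}

\begin{proof}
Necessity is clear. Conversely, inner regularity gives $f_0(U)\le f_1(U+C)$ for every open set $U$. By \cite[Theorem 11]{Str}, this is equivalent to the existence of a plan concentrated on the closed set $\{y-x\in C\}$. We conclude by Theorem \ref{DOM}.
\end{proof}

Consider finally the supremal problem
$$(M_\infty)\quad\min\big\{\gamma\text{-}\operatorname{ess\,sup}\,g(y-x):\ \gamma\in\Pi(f_0,f_1)\big\}.$$
Optimal maps were obtained in \cite{CDJ} for the Euclidean norm, in \cite{JS} for norms whose unit ball has countably many flat parts, and in \cite{Jyl} for strictly quasiconvex $g$. None of these restrictions is needed.

\begin{thm}
Assume that $f_0\ll dx$ and that the sublevel sets of $g:\R^d\to[0,+\infty]$ are closed and convex. Then $(M_\infty)$ has a solution induced by a map. In particular, this holds for every norm on $\R^d$.
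\end{thm}

\begin{proof}
Let $L$ be the infimum. If $L=+\infty$, any transport map is a solution, and Theorem \ref{DOM} provides one. Otherwise, the sets of plans concentrated on $\{g(y-x)\le L+1/n\}$ are nonempty, compact and decreasing in $n$. So some plan has all its displacements in the convex set $\{g\le L\}$. By Theorem \ref{DOM}, the same is true of some map.
\end{proof}

\end{document}
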